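\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usetikzlibrary{backgrounds}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gc}{R\Gamma_c}
\newcommand{\fr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Tate Homology and Contact Non-Squeezing at Rational Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which large ellipsoids obey Gromov's non-squeezing theorem in the contact manifold $\R^{2n}\times S^1$, $n\ge2$. If the capacities of the axes are $\frac32\le a_1\le\dots\le a_n$, then the prequantized ellipsoid cannot be squeezed into a thinner cylinder if and only if $a_1$ is a fraction whose numerator is at most $a_2$. We also compute the optimal cylinder on open sets of ellipsoids, and every rational number $\ge\frac32$ occurs as its capacity. The obstruction comes from Tate homology. It allows us to pass from action level $k$ to action level $pk$, and together with the product structure it reaches composite numerators, which the known integer and prime valued contact capacities miss. An explicit contact flow shows that the obstruction is sharp.
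\end{abstract}

\section{Introduction}

Gromov's non-squeezing theorem \cite{Gro85} says that no Hamiltonian motion pushes a region of phase space into a cylinder thinner than a ball inside that region. It is often read as a classical form of the uncertainty principle, and it holds at all scales. This changes when we add a phase angle and allow all contact motions of the prequantized space $\R^{2n}\times S^1$. The length of the circle now plays the role of Planck's constant. Eliashberg, Kim and Polterovich \cite{EKP06} found that for $n\ge2$ balls below this scale can be made arbitrarily small, whereas balls of integer capacity obey Gromov's theorem. It is then natural to ask which domains keep their full symplectic rigidity. Ellipsoids are the basic test case, since their symplectic answer is as simple as possible: the best cylinder is the one around the shortest axis.

To state the contact answer we need some notation. Let $S^1=\R/\Z$ and write points of $\C^n=\R^{2n}$ as $z=x+iq$. The contact form on $\R^{2n}\times S^1$ is $dt+\lambda$ with $\lambda=\frac12\sum(x_jdq_j-q_jdx_j)$. For $a_1\le\dots\le a_n$ put
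\[
E(a_1,\dots,a_n)=\Big\{\sum_j\frac{\pi|z_j|^2}{a_j}<1\Big\},\qquad Z(r)=\{\pi|z_1|^2<r\},
\]
and for $U\subset\R^{2n}$ put $\widehat U=U\times S^1$. A \textit{squeezing} of $\widehat U$ into $\widehat V$ is a compactly supported contact isotopy, starting at the identity, whose time one map sends the closure of $\widehat U$ into $\widehat V$. The \textit{contact cylindrical capacity} is
\[
c(U)=\inf\{r\mid \widehat U\text{ can be squeezed into }\widehat Z(r)\}.
\]
For an ellipsoid we have $c(E)\le a_1$, and Gromov's theorem survives exactly when equality holds.

\medskip\noindent\textbf{Theorem~A}\\
\textit{Let $n\ge2$ and $E=E(a_1,\dots,a_n)$ with $\frac32\le a_1\le\dots\le a_n$.}
\begin{itemize}
\item \textit{We have $c(E)=a_1$ if and only if $a_1$ is rational and its numerator in lowest terms is at most $a_2$.}
\item \textit{If $K/J\ge\frac32$ is a fraction in lowest terms with $K\le a_2$ and $0\le J-K/a_1<1/a_2$, then $c(E)=K/J$.}
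\end{itemize}

In particular every rational number $\ge\frac32$ is the value of $c$ on a non-empty open set of ellipsoids. The last inequality in the theorem has a simple meaning in the moment triangle of $E$. It says that the marked point lies above the hypotenuse, and in that case the shaded tip can be pressed against the dashed line:
\begin{center}
\begin{tikzpicture}[framed]
\fill[gray!35] (5.2,0)--(7,0)--(5.2,0.771)--cycle;
\draw[->] (0,0)--(8,0) node[right] {$\pi|z_1|^2$};
\draw[->] (0,0)--(0,3.4) node[right] {$\pi|z_2|^2$};
\draw[thick] (0,3) node[left] {$a_2$}--(7,0) node[below] {$a_1$};
\draw[dashed] (5.2,0) node[below] {$K/J$}--(5.2,3);
\fill (5.2,1.3) circle[radius=0.06] node[right] {$(K/J,\,1/J)$};
\end{tikzpicture}
\end{center}
The picture is not to scale. As an example, Theorem~A gives
\[
c\big(E(\tfrac{12}{5},a_2)\big)=\tfrac73\quad\text{for }7\le a_2<12,\qquad
c\big(E(\tfrac{12}{5},a_2)\big)=\tfrac{12}{5}\quad\text{for }a_2\ge12 .
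\]

Let us compare this with earlier work. The theorem of \cite{EKP06}, reproved by Sandon \cite{San11}, gives $c(E)\ge\lfloor a_1\rfloor$. Chiu \cite{Chi17}, following an idea of Tamarkin, and Fraser \cite{Fra16} used cyclic groups of prime order to show that a ball of capacity larger than one cannot be squeezed into a smaller \emph{ball}, see also \cite{FSZ23}. The closest result is due to Zhang \cite{Zha21}. He constructs contact capacities whose $j$-th member, on a large ellipsoid, is the $j$-th Ekeland--Hofer capacity rounded up to the next prime. They imply the lower bounds in Theorem~A when the numerator is prime. For $E(\frac{12}5,12)$ they give only $c\ge\frac73$, so they do not see the jump in the example. What Theorem~A adds is the obstruction for arbitrary numerators, together with the fact that the threshold $a_2=K$ is sharp.

The proof uses the sheaf theoretic model of filtered Floer homology. In Section~\ref{proj} we recall how it attaches a graded algebra to an open subset of $\R^{2n}\times S^1$, with one piece for each integer action level. In Section~\ref{ell} we show that for an ellipsoid each piece is one dimensional. Section~\ref{CapI} contains the construction of the squeezings and is independent of the rest. For the obstruction we use Tate homology, as does Ruck \cite{Ruc22}: in his setting an acyclic Floer complex with a free action of a finite group is a complete resolution, so the equivariant theory is the Tate homology of the group and is non-zero in every degree. In our case the group $\Z_p=\Z/p\Z$ rotates loops. It acts freely away from the $p$-fold iterated loops, and this leads to the following theorem, proved in Section~\ref{Tate}.

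\medskip\noindent\textbf{Theorem~B}\\
\textit{Let $p$ be a prime and let $A$ be a sheaf kernel with coefficients in $\F_p$, bounded below. Write $A^p$ for its $p$-fold composition and $\Tr$ for the trace. Then there is an isomorphism of Tate homologies, natural in $A$,}
\[
TH\big(\Z_p,\Tr(A^p)\big)\cong TH\big(\Z_p,\Tr(A)^{\otimes p}\big).
\]

For an ellipsoid both sides are the Tate homology of the group $\Z_p$. Theorem~B is a localization statement of a well known kind. Compare \cite{Sei15,SZ21} for Floer homology, \cite{Kal08,LT16} for Hochschild homology and \cite{Tre19} for sheaves. The new step is its use in Section~\ref{CapII}. A squeezing induces a map between two graded algebras. Theorem~B transports the non-vanishing of this map from level $k$ to level $pk$, and the product transports it along sums and differences. We show that these two operations lead from level $1$ to level $K$, where the map has to vanish.

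\section{Microlocal Projectors}
\label{proj}
Fix a prime $p$ and put $\F=\F_p$. Let $X=\R^n\times\R$ with coordinates $(q,t)$. After replacing $t$ by $t-x\cdot q/2$ the contact form on the cover $\R^{2n}\times\R$ is $dt+x\,dq$. This change commutes with translations in $t$ and preserves the sets $U\times\R$. It identifies $\R^{2n}\times\R$ with the set of rays of covectors $\tau(dt+x\,dq)$, $\tau>0$, in $T^*X$.

We work in the derived $\infty$-category $D(X)$ of sheaves of $\F$-vector spaces. A \textit{kernel} is an object of $D(X\times X)$, or equivalently a colimit preserving endofunctor of $D(X)$. We write $(q,t)$ for its output variables and $(q',t')$ for its input variables. Composition of kernels is denoted by $\circ$. Its unit $\one$ is the constant sheaf on the diagonal $\Delta$, and $\mathsf T_c$ is the kernel of the translation by $c$ in $t$. The \textit{trace} of a kernel is
\[
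\Tr(A)=\Gc(X,\Delta^*A),
\]
so that $\Tr(\one)=\F[-n-1]$. Verdier duality gives a natural isomorphism
\begin{equation}
\label{dual}
\Hom(A,\one[j])\cong \big(H^{n+1-j}\Tr(A)\big)^*,\qquad g\mapsto \Tr(g).
\end{equation}

For an open set $\mathcal U\subset\R^{2n}\times S^1$ let $\Omega_{\mathcal U}\subset T^*X$ be the open cone over its preimage in $\R^{2n}\times\R$. We use the following two known results.
\begin{enumerate}
\item[(P1)] The sheaves whose microsupport misses $\Omega_{\mathcal U}$ form a subcategory which is closed under limits and colimits. The projection onto its left orthogonal is given by a kernel $P_{\mathcal U}$ with a counit $P_{\mathcal U}\to\one$. See \cite[Section 3]{KSZ23}.
\item[(P2)] A homogeneous Hamiltonian isotopy of the complement of the zero section in $T^*X$ has a unique quantization by a family of kernels starting at $\one$. These kernels are invertible and locally bounded, their supports are proper over both factors, and they move microsupports by the isotopy. See \cite[Proposition 3.2 and Theorem 3.7]{GKS12}, and \cite{Kuo23} for unbounded sheaves.
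\end{enumerate}
By the universal property in (P1) the counit induces $P_{\mathcal U}\circ P_{\mathcal U}\cong P_{\mathcal U}$, and for $\mathcal U\subset\mathcal V$ there is a unique morphism $P_{\mathcal U}\to P_{\mathcal V}$ compatible with the counits.

\begin{definition}
Put $A_{\mathcal U}=\mathsf T_{-1}\circ P_{\mathcal U}$ and, for every integer $k\ge1$,
\[
R_k(\mathcal U)=\bigoplus_{j\in\Z}\Hom(A_{\mathcal U}^k,\one[j]).
\]
We call $k$ the \textit{level}. Composition of kernels defines an associative product $R_k\otimes R_l\to R_{k+l}$.
\end{definition}
These are the non-equivariant Chiu--Tamarkin groups, see \cite{Chi17,Zha21,Zha23}. An inclusion $\mathcal U\subset\mathcal V$ gives a morphism $A_{\mathcal U}\to A_{\mathcal V}$, hence restriction maps $R_k(\mathcal V)\to R_k(\mathcal U)$ which respect products.

\begin{proposition}
\label{inv}
Let $\psi$ be the time one map of a compactly supported contact isotopy of $\R^{2n}\times S^1$. There are degree preserving isomorphisms $R_k(\psi(\mathcal U))\cong R_k(\mathcal U)$ which respect products and restriction maps. If $A_{\mathcal U}$ is bounded below, then so is $A_{\psi(\mathcal U)}$.
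\end{proposition}
\begin{proof}
Lift the isotopy to $\{\tau>0\}\subset T^*X$. Its support is bounded in $(q,x)$, so it extends by the identity to a homogeneous Hamiltonian isotopy of the complement of the zero section. Let $\Phi$ be the kernel from (P2) at time one. The isotopy commutes with integer translations in $t$, so by uniqueness $\Phi$ commutes with $\mathsf T_1$. Further, $\Phi$ agrees with $\one$ for large $|q|$. Together with periodicity and properness this shows that $\Phi$ is bounded, and the same holds for $\Phi^{-1}$.

The equivalence $\Phi$ maps the subcategory of (P1) for $\mathcal U$ onto the one for $\psi(\mathcal U)$. Hence $\Phi\circ P_{\mathcal U}\circ\Phi^{-1}\cong P_{\psi(\mathcal U)}$, compatibly with counits and therefore with inclusions. It follows that $\Phi\circ A_{\mathcal U}\circ\Phi^{-1}\cong A_{\psi(\mathcal U)}$. Conjugation by $\Phi$ is an equivalence which preserves $\circ$ and $\one$, and this gives the claim.
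\end{proof}

\section{The Ellipsoid and its Discrete Action Functional}
\label{ell}
Let $E=E(a_1,\dots,a_n)$ and abbreviate $P_E=P_{\widehat E}$. This kernel has an explicit description. For $0<h<a_1/4$ the time $h$ map of the harmonic oscillator $\sum\pi|z_i|^2/a_i$ has the generating function
\[
S_h(q,q')=\sum_{i=1}^n\frac{(q_i^2+q_i'^2)\cos\vartheta_i-2q_iq_i'}{2\sin\vartheta_i},\qquad \vartheta_i=\frac{2\pi h}{a_i}.
\]
For an integer $M\ge3$ let $\Sigma_M$ be the set of all $(s,q^0,\dots,q^M,t,t')$ with $0<s<Ma_1/4$ and
\[
t-t'\ \ge\ s+\sum_{j=1}^M S_{s/M}(q^{j-1},q^j),
\]
together with the points with $s=0$, $q^0=\dots=q^M$ and $t\ge t'$. The next result is due to Chiu \cite[Section 3]{Chi17} for balls. For ellipsoids it is a case of Zhang's formula for toric domains \cite{Zha21}, which is also reviewed in \cite{KSZ23}.
\begin{enumerate}
\item[(P3)] There is a sheaf $\mathcal S$ on $[0,\infty)\times X\times X$ which, for every $M$, is given over $s<Ma_1/4$ by the direct image with proper supports of the constant sheaf on $\Sigma_M$. Here $q=q^0$ and $q'=q^M$. The kernel $P_E$ is the direct image with proper supports of $\mathcal S$ along $s$, and the counit is the restriction to $s=0$, $t=t'$.
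\end{enumerate}
In particular $P_E$ is bounded below and depends on $t,t'$ only through $t-t'$.

For ellipsoids it is useful to allow real levels. For $T\ge0$ let $I_T$ be the constant sheaf on $\{q=q',\ t-t'\ge-T\}$ and put
\[
A_{E,T}=P_E\circ I_T\cong\mathsf T_{-T}\circ P_E,\qquad R_T(E)=\bigoplus_j\Hom(A_{E,T},\one[j]).
\]
The kernels $I_T$ act by convolution in $t$. They therefore commute naturally with all kernels that depend only on $t-t'$, and $I_S\circ I_T\cong I_{S+T}$. Since $P_E$ is idempotent we get associative isomorphisms
\begin{equation}
\label{add}
A_{E,S}\circ A_{E,T}\cong A_{E,S+T}.
\end{equation}
They define products $R_S(E)\otimes R_T(E)\to R_{S+T}(E)$, and at integer levels we recover the algebra of $\widehat E$.

Let $E'=E(a_1',\dots,a_n')$ with $a_i\le a_i'$, and let $0\le T'\le T$. The morphism $P_E\to P_{E'}$ and the restriction $I_T\to I_{T'}$ give a morphism
\[
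\iota:A_{E,T}\to A_{E',T'}.
\]
The isomorphisms \eqref{add} are natural with respect to these morphisms, so the maps $\iota^*$ respect products. Finally, the counit and the restriction $I_T\to\one$ define a class $e_T\in R_T(E)$. It satisfies $\iota^*e_{T'}=e_T$, and $e_0$ is the unit of the product.

\begin{proposition}
\label{comp}
Put $N_E(T)=\sum_i\lfloor T/a_i\rfloor$. For every $T\ge0$ we have
\[
\Tr(A_{E,T})\cong\F[-n-1-2N_E(T)].
\]
Hence $R_T(E)$ is one dimensional and lies in degree $-2N_E(T)$. If $T<a_1$, then $e_T\neq0$.
\end{proposition}
\begin{proof}
This is the computation of \cite{Chi17,Zha21}. We repeat it because we need it without any relation between $T$ and $p$.

To form the trace we set $q^0=q^M$ and $t-t'=T$. The remaining free variable $t$ contributes a shift by $[-1]$. Over a point $s>0$ we are left with the set $\{Q_s\le T-s\}$, where
\[
Q_s=\sum_{j\in\Z/M}S_{s/M}(q^{j-1},q^j)
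\]
is the discrete action functional, a quadratic form on $(\R^n)^M$. If $s>T$, scaling identifies this set with $\{Q_s=T-s\}\times[1,\infty)$, which has no compactly supported cohomology. So we may restrict to $s\in[0,T]$ and fix $M>4T/a_1$. Let $W$ be the resulting closed subset of $[0,T]\times(\R^n)^M$.

The discrete Fourier modes diagonalize all the forms $Q_s$ at once. The eigenvalues are
\[
\frac{\cos\vartheta_i-\cos(2\pi m/M)}{\sin\vartheta_i},\qquad \vartheta_i=\frac{2\pi s}{Ma_i},\quad -\frac M2<m\le\frac M2 ,
\]
and such an eigenvalue is non-positive exactly when $|m|\le s/a_i$. Let $V_s$ be the real span of these modes. It increases with $s$ and has dimension $n+2N_E(s)$. The space $V_0$ of constant loops is the fibre of $W$ over $s=0$.

For $0<s\le T$ the projection $\{Q_s\le T-s\}\to V_s$ is proper, and its fibres are compact convex sets containing the origin. Hence restriction to the closed subset $W'=\{(s,v)\mid v\in V_s\}$ is an isomorphism on $\Gc$ over each $s$, and so $\Gc(W)\cong\Gc(W')$. The projection $W'\to V_T$ is proper and its fibres are closed intervals. Therefore
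\[
\Gc(W)\cong\Gc(V_T)=\F[-n-2N_E(T)].
\]
This gives the first claim, and the second follows from \eqref{dual}. If $T<a_1$, then $W'=[0,T]\times V_0$. The map $\Tr(e_T)$ is the restriction to $s=0$, so it is an isomorphism.
\end{proof}

\section{The Cylindrical Capacity of Ellipsoids I}
\label{CapI}
In this section we prove the upper bounds in Theorem~A. The hypersurface $\pi|z_1|^2=K/J$ is foliated by closed characteristics, and any contact flow that commutes with the corresponding circle action preserves its two sides. We look for such a flow which presses the outer part of the ellipsoid against the hypersurface. In the quotient by the circle action the cross section of the ellipsoid lies in a cylinder of capacity less than one. These are the cylinders whose flexibility was discovered in \cite{EKP06}.

\begin{theorem}
\label{squeeze}
Let $n\ge2$, let $E=E(a_1,\dots,a_n)$ and let $K,J$ be coprime positive integers. Assume that $\delta=J-K/a_1$ satisfies
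\[
0\le\delta<\min\{1/a_2,\,1/K\}.
\]
Then $\widehat E$ can be squeezed into $\widehat Z(r)$ for every $r>K/J$.
\end{theorem}
\begin{proof}
We work in the symplectization $\C^n\times\R_{>0}\times S^1$ with coordinates $(\zeta,y,t)$, where $\zeta=\sqrt y\,z$. Write $\zeta_j=\sqrt{\mu_j/\pi}\,e^{2\pi i\theta_j}$. The Liouville form is $y\,dt+\sum\mu_jd\theta_j$, and $\pi|z_j|^2=\mu_j/y$. Contact flows correspond to Hamiltonians which are homogeneous of degree one in $(\mu,y)$.

Choose integers $K',J'$ with $K'J-KJ'=1$ and $0\le J'<J$. Then $1\le K'\le K$. Put
\[
u=J\mu_1-Ky,\qquad v=K'y-J'\mu_1,
\]
so that
\begin{equation}
\label{back}
\mu_1=K'u+Kv,\qquad y=J'u+Jv .
\end{equation}
With the angles $\varphi=K'\theta_1+J't$ and $\varphi'=K\theta_1+Jt$ we have $y\,dt+\mu_1d\theta_1=u\,d\varphi+v\,d\varphi'$. On the open set $O=\{\mu_1>0,\ v>0\}$ define $w=\sqrt{v/\pi}\,e^{2\pi i\varphi'}$. Then $(u,\varphi,w,\zeta_2,\dots,\zeta_n)$ are symplectic coordinates on $O$. By \eqref{back} their range contains all points with $u\ge0$ and $w\ne0$.

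Consider the flow $\Psi_s$ given by
\[
(w,\zeta_2)\longmapsto\big(w\cosh s+\bar\zeta_2\sinh s,\ \zeta_2\cosh s+\bar w\sinh s\big),
\]
with all other coordinates fixed. Up to sign its Hamiltonian is $H=\operatorname{Im}(w\zeta_2)$, which is homogeneous of degree one. The flow preserves $u$ and $v-\mu_2=\pi(|w|^2-|\zeta_2|^2)$. So it is defined for all times on the subset $\{u\ge0,\ v>\mu_2\}$ of $O$. On this subset we have for $s\ge0$
\begin{equation}
\label{grow}
v\circ\Psi_s\ \ge\ \big(\sqrt v-\sqrt{\mu_2}\big)^2\cosh^2s .
\end{equation}

Let $C$ be the part of the closure of $\widehat E$ on which $u\ge0$, placed at $y=1$. We claim that $v>\mu_2$ on $C$. The pair $(\mu_1,\mu_2)$ lies in the triangle with vertices $(K/J,0)$, $(K/J,a_2\delta/J)$ and $(a_1,0)$. At these vertices the affine function $v-\mu_2=K'-J'\mu_1-\mu_2$ takes the values
\[
\frac1J,\qquad\frac{1-a_2\delta}{J},\qquad\frac{a_1(1-K'\delta)}{K}.
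\]
All three are positive by assumption, which proves the claim. For $u\ge0$ and $v>0$ equation \eqref{back} gives
\[
\pi|z_1|^2=\frac KJ+\frac{u}{Jy}\le\frac KJ+\frac{u}{J^2v}.
\]
Since $C$ is compact, \eqref{grow} provides an $s_0>0$ with $\pi|z_1|^2<r$ on $\Psi_{s_0}(C)$.

It remains to cut off the flow. The image of $O$ in $\R^{2n}\times S^1$ is invariant under the torus that rotates $\theta_1,\dots,\theta_n,t$. So there is a torus invariant function $\chi$, with compact support in this image, which equals one near the image of the compact set $\bigcup_{0\le s\le s_0}\Psi_s(C)$. The Hamiltonian $\chi H$, extended by zero, generates a compactly supported contact flow. On $C$ this flow agrees with $\Psi_s$ up to time $s_0$. Moreover $\chi H$ does not depend on $\varphi$, so the flow preserves $u$ everywhere. The remaining points of the closure of $\widehat E$ therefore stay in $\{u<0\}=\widehat Z(K/J)$.
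\end{proof}

\begin{corollary}
\label{flex}
Let $n\ge 2$ and $a_1>1$. If $a_1$ is irrational, or rational with numerator in lowest terms larger than $a_2$, then $c(E)<a_1$.
\end{corollary}
\begin{proof}
It suffices to find $K,J$ as in Theorem~\ref{squeeze} with $\delta>0$, because then $K/J<a_1$. If $a_1$ is irrational, take a continued fraction convergent $J/K$ of $1/a_1$ which lies above $1/a_1$ and has $K>a_2$. Then $0<\delta<1/K<1/a_2$. If $a_1=K_0/J_0$ in lowest terms with $K_0>a_2$, solve $JK_0-KJ_0=1$ with $1\le K<K_0$. Then $\delta=1/K_0$.
\end{proof}

If $a_1=K_0/J_0$ with $K_0\le a_2$, every positive $\delta$ is at least $1/a_2$ and the construction gives nothing. To show that no other construction can do better we need the equivariant theory.

\section{Equivariant Traces and Tate Homology}
\label{Tate}
Let $G=\Z_p$ and let $\kappa\in H^2(G;\F)$ be the periodicity class. For a bounded complex $C$ of $\F[G]$-modules, Tate homology is computed from a complete resolution of $G$, see \cite[Chapter VI]{Bro82}. Since this resolution can be chosen $2$-periodic, the result is, up to reindexing, the equivariant cohomology with $\kappa$ inverted. We take this as the definition for all complexes that are bounded below.

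\begin{definition}
For a complex $C$ of $\F[G]$-modules which is bounded below put
\[
TH(G,C)=H^*(G;C)[\kappa^{-1}].
\]
\end{definition}
This functor turns distinguished triangles into long exact sequences. For the trivial module it is the Tate homology of $G$, which equals $\F$ in every degree. For equivariant sheaves we refer to \cite{BL94}.

\begin{lemma}
\label{free}
Let $G$ act freely on a manifold $Y$ and let $\mathcal A$ be an equivariant complex of sheaves on $Y$ which is bounded below. Then $TH(G,\Gc(Y,\mathcal A))=0$.
\end{lemma}
\begin{proof}
A class in $H^m(G;\Gc(Y,\mathcal A))$ comes from the truncation $\tau_{\le m}\mathcal A$. The truncation descends to a bounded complex on the manifold $Y/G$, and its equivariant cohomology is the compactly supported cohomology of that complex. This vanishes in high degrees, so the class is killed by a power of $\kappa$.
\end{proof}

Now let $A$ be a kernel. The group $G$ permutes the factors of $X^p$ and of $(X\times X)^p$ cyclically, and $A^{\boxtimes p}$ is an equivariant complex which depends functorially on $A$. The map
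\[
\gamma:X^p\to(X\times X)^p,\qquad (x_j)_{j\in\Z_p}\mapsto (x_j,x_{j+1})_{j\in\Z_p}
\]
is equivariant. Base change and the projection formula give a natural isomorphism
\[
\Tr(A^p)\cong\Gc(X^p,\gamma^*A^{\boxtimes p}),
\]
and in this way $\Tr(A^p)$ becomes a complex of $\F[G]$-modules. This is the action used in \cite{Chi17,Zha21}. Its relation to the rotation of Hochschild chains is explained in \cite{LZ26}. We can now prove Theorem~B.

\begin{theorem}
\label{tate}
For kernels $A$ which are bounded below there is a natural isomorphism
\[
TH\big(G,\Tr(A^p)\big)\cong TH\big(G,\Tr(A)^{\otimes p}\big).
\]
\end{theorem}
\begin{proof}
By the K\"unneth formula $\Tr(A)^{\otimes p}\cong\Gc(X^p,(\Delta^*A)^{\boxtimes p})$. The fixed point set of $G$ in $X^p$ is the diagonal copy of $X$. On it the maps $\gamma$ and $\Delta^p$ coincide, so both equivariant complexes restrict to $(\Delta^*A)^{\otimes p}$. We obtain natural equivariant restriction maps
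\[
\Tr(A^p)\longrightarrow\Gc\big(X,(\Delta^*A)^{\otimes p}\big)\longleftarrow\Tr(A)^{\otimes p}.
\]
Their fibres are complexes of compactly supported sections over $X^p\setminus X$. Since $p$ is prime, $G$ acts freely there. By Lemma~\ref{free} both maps are isomorphisms on Tate homology.
\end{proof}

\begin{corollary}
\label{step}
Let $f:A\to B$ be a morphism of kernels which are bounded below, and assume that $\Tr(f)$ is non-zero on cohomology. Assume further that the cohomologies of $\Tr(A^p)$ and $\Tr(B^p)$ are one dimensional, in degrees $a$ and $b$ respectively. Then $a\ge b$. If $a=b$, then $\Tr(f^p)$ is an isomorphism.
\end{corollary}
\begin{proof}
Since $\F$ is a field, there are an integer $m$ and maps $\F[m]\to\Tr(A)$ and $\Tr(B)\to\F[m]$ whose composition with $\Tr(f)$ is the identity. Hence the identity of $\F[m]^{\otimes p}$ factors through $\Tr(f)^{\otimes p}$. A one dimensional representation of $G$ over $\F$ is trivial, so the Tate homology of $\F[m]^{\otimes p}$ is that of $G$ and does not vanish. Thus $\Tr(f)^{\otimes p}$ is non-zero on Tate homology, and by Theorem~\ref{tate} so is $\Tr(f^p)$.

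In the derived category of $\F[G]$-modules we have $\Tr(A^p)\cong\F[-a]$ and $\Tr(B^p)\cong\F[-b]$. So $\Tr(f^p)$ is a non-zero element of $H^{a-b}(G;\F)$. This group vanishes for $a<b$, and for $a=b$ its non-zero elements are isomorphisms.
\end{proof}

\begin{remark}
Without the group action the map $\Tr(f^p)$ is zero as soon as $a\ne b$, and it cannot tell $a>b$ from $a<b$. The inequality comes from the non-vanishing of the Tate homology of $G$.
\end{remark}

\section{The Cylindrical Capacity of Ellipsoids II}
\label{CapII}
We now turn to the lower bound.

\begin{theorem}
\label{rigid}
Let $K,J$ be coprime positive integers with $K/J\ge\frac32$ and let $E=E(K/J,K,\dots,K)$. Then $\widehat E$ cannot be squeezed into $\widehat Z(K/J)$.
\end{theorem}

For the proof we need the product of an ellipsoid at levels below $a_2$. It can also be read off from Corollary~\ref{step}.

\begin{lemma}
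\label{iso}
Let $E=E(a_1,\dots,a_n)$ and $E'=E(a_1',\dots,a_n')$ with $a_i\le a_i'$, and let $0\le T'\le T$. If $\lfloor T/a_i\rfloor=\lfloor T'/a_i'\rfloor$ for all $i$, then $\iota^*:R_{T'}(E')\to R_T(E)$ is an isomorphism.
\end{lemma}
\begin{proof}
Since $\lfloor x/p\rfloor=\lfloor\lfloor x\rfloor/p\rfloor$, the assumption also holds for the levels $T/p^m$ and $T'/p^m$ with any $m\ge0$. For large $m$ both levels are smaller than $a_1$. Then both groups are generated by the classes $e$ of Proposition~\ref{comp}, and $\iota^*$ is an isomorphism. Under \eqref{add} the $p$-th power of the morphism $\iota$ for $m$ is the morphism $\iota$ for $m-1$. By Proposition~\ref{comp} the traces of its source and target lie in the same degree. So Corollary~\ref{step} and \eqref{dual} carry the claim from $m$ to $m-1$, down to $m=0$.
\end{proof}

\begin{lemma}
\label{prod}
Let $S,T\ge0$ with $S+T<a_2$ and $\lfloor S/a_1\rfloor+\lfloor T/a_1\rfloor=\lfloor (S+T)/a_1\rfloor$. Then the product $R_S(E)\otimes R_T(E)\to R_{S+T}(E)$ is an isomorphism.
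\end{lemma}
\begin{proof}
Put $i=\lfloor S/a_1\rfloor$ and $j=\lfloor T/a_1\rfloor$. Choose $m$ with $p^m\ge i+j$, and let $E'=E(a_1,L,\dots,L)$ with $L>\max\{a_n,p^ma_1\}$. Then $N_{E'}(la_1)=l$ for all integers $0\le l\le p^m$. Let
\[
\sigma:A_{E',a_1}\to\one[-2]
\]
generate $R_{a_1}(E')$. Suppose that $\sigma^l\ne0$ and $pl\le p^m$. Apply Corollary~\ref{step} to $\sigma^l:A_{E',la_1}\to\one[-2l]$. The traces of the two $p$-th powers both lie in degree $n+1+2pl$, so $\sigma^{pl}\neq0$. By induction $\sigma^{p^m}\ne0$. Hence $\sigma^l$ generates $R_{la_1}(E')$ for all $0\le l\le p^m$, where $\sigma^0=e_0$.

By Lemma~\ref{iso} the classes $\iota^*\sigma^i$, $\iota^*\sigma^j$ and $\iota^*\sigma^{i+j}$ generate $R_S(E)$, $R_T(E)$ and $R_{S+T}(E)$. The third is the product of the first two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Note that $K\ge2$. We choose for $p$ any prime divisor of $K$ and put $\nu=J/K\le\frac23$.

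Suppose that $\psi$ is the time one map of a squeezing. By compactness there are, for every small $\varepsilon>0$ and a suitable $L>K$, ellipsoids
\[
E_-=E\big((1+\varepsilon)\tfrac KJ,(1+\varepsilon)K,\dots,(1+\varepsilon)K\big),\qquad
E_+=E\big((1-\varepsilon)\tfrac KJ,L,\dots,L\big)
\]
with $\mathcal U:=\psi(\widehat E_-)\subset\widehat E_+$. For $1\le k<K$ the number $k\nu$ is not an integer. So for small $\varepsilon$ we have
\begin{equation}
\label{degrees}
N_{E_-}(k)=N_{E_+}(k)=\lfloor k\nu\rfloor\quad(1\le k<K),\qquad N_{E_-}(K)=J-1,\quad N_{E_+}(K)=J .
\end{equation}
The inclusion gives a morphism $f:A_{\mathcal U}\to A_{\widehat E_+}$ of kernels which are bounded below. By Proposition~\ref{inv} it induces maps
\[
f_k:R_k(E_+)\longrightarrow R_k(\mathcal U)\cong R_k(E_-)
\]
between one dimensional spaces, and these maps respect products. By \eqref{dual} the map $f_k$ is dual to $\Tr(f^k)$, and the cohomology of $\Tr(A_{\mathcal U}^k)$ is one dimensional of degree $n+1+2N_{E_-}(k)$.

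Call a level $1\le k<K$ \textit{good} if $f_k\ne0$, and write $\fr{k}$ for the fractional part of $k\nu$. We establish three rules.
\begin{enumerate}
\item[(a)] \textit{The level $1$ is good.}

Take a ball $V$ so large that $\widehat V$ contains $\widehat E_\pm$ and the support of the isotopy. Then $\psi(\widehat V)=\widehat V$. The restriction $R_1(V)\to R_1(E_-)$ maps $e_1$ to $e_1$, which is non-zero because $K/J>1$. By Proposition~\ref{inv} the restriction $R_1(V)\to R_1(\mathcal U)$ is non-zero as well, and it factors through $f_1$.

\item[(b)] \textit{Let $1\le k<m<K$ and $\fr{k}\le\fr{m}$. Then $m$ is good if and only if both $k$ and $m-k$ are good.}

The assumption means that $\lfloor k\nu\rfloor+\lfloor(m-k)\nu\rfloor=\lfloor m\nu\rfloor$. By \eqref{degrees} and Lemma~\ref{prod} the product $R_k\otimes R_{m-k}\to R_m$ is an isomorphism for both $E_+$ and $E_-$. Under these isomorphisms $f_m=f_k\otimes f_{m-k}$.

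\item[(c)] \textit{If $k$ is good and $pk<K$, then $pk$ is good. The level $K/p$ is not good.}

If $k$ is good, Corollary~\ref{step} applies to $f^k$. It gives $N_{E_-}(pk)\ge N_{E_+}(pk)$, and $f_{pk}\ne0$ in the case of equality. By \eqref{degrees} equality holds for $pk<K$, while the inequality fails for $pk=K$.
\end{enumerate}

It remains to see that these rules contradict each other. Let $k$ be the smallest level which is not good. By (a) and (c) it exists and satisfies $2\le k\le K/p$. If we had $\fr{l}\le\fr{k}$ for some $1\le l<k$, then (b) would make $k$ good. Hence
\[
\fr{k}<\fr{1}=\nu\qquad\text{and}\qquad\fr{k}\le\fr{2}.
\]
For $\nu\le\frac12$ the first inequality gives $\fr{k}<1-\nu$. For $\frac12<\nu\le\frac23$ the second gives $\fr{k}\le2\nu-1\le1-\nu$. So in both cases
\begin{equation}
\label{small}
\fr{k}\le1-\nu .
\end{equation}
Since $k$ is not good, (b) also shows that
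\begin{equation}
\label{later}
\fr{m}<\fr{k}\qquad\text{for every good level } m\ge k .
\end{equation}

Now take $m=p(k-1)$. Then $k\le m\le K-p$, and $m$ is good by (c). From \eqref{small} and \eqref{later} we get $\fr{m}<1-\nu$, and so
\[
\fr{m+1}=\fr{m}+\nu\ge\fr{1}.
\]
We have $m+1<K$, and the levels $1$ and $m$ are good. By (b) the level $m+1$ is good. But $\fr{m+1}\ge\nu>\fr{k}$, which contradicts \eqref{later}.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $K/J$ be as in the second statement. Then $K/J\le a_1$ and $K\le a_2$, so $E$ contains $E(K/J,K,\dots,K)$. Theorem~\ref{rigid} gives $c(E)\ge K/J$. Further $0\le J-K/a_1<1/a_2\le1/K$, so Theorem~\ref{squeeze} gives $c(E)\le K/J$. This proves the second statement. Its case $a_1=K/J$ is one direction of the first statement, and the other direction is Corollary~\ref{flex}.
\end{proof}

\begin{remark}
Beyond $K/J>1$, the bound $\frac32$ was only needed for \eqref{small}. If $K$ is a power of $p$, then the rules (a) and (c) already contradict each other. Theorem~\ref{rigid} therefore also holds for all fractions $K/J>1$ whose numerator is a prime power. For $1<a_1<\frac32$ the question whether $c(E)=a_1$ is thus left open only for fractions whose numerator is at most $a_2$ and has two different prime factors. The first such case is $E(\frac65,6)$. We also do not determine the exact value of $c(E)$ outside the parameter ranges in the second statement of Theorem~A.
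\end{remark}

\end{document}
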